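\documentclass[11pt]{amsart}
\usepackage{mathrsfs}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm, centering]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\scrA}{\mathscr{A}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\abs}[1]{\lvert {#1} \rvert}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
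\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title[A sieve proof of the endpoint estimates]
{A sieve proof of the endpoint estimates for averages over prime numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We give a short proof of Trojan's endpoint estimate for the maximal function over the primes, in the stronger
	form of a weak type $L \log L$ inequality. Its only input on the distribution of primes is a pair of elementary
	bounds due to Chebyshev and Mertens. As a consequence, ergodic averages along the primes converge almost
	everywhere for every function in $L \log L$, and in particular in $L(\log L)^2(\log \log L)$.
\end{abstract}

\maketitle

\section{Introduction}
Consider a probability space $(X, \calB, \mu)$ and a measure preserving map $T: X \rightarrow X$. By Birkhoff's
theorem \cite{birk}, integrability of $f$ is enough for its averages along the orbits of $T$ to converge almost
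everywhere. This is no longer so when the orbit is sampled at prime times. Write $\PP_N$ for the set of primes in
$[1, N]$ and $\pi(N)$ for their number, and put
\[
	\scrA_N f(x) = \frac{1}{\pi(N)} \sum_{p \in \PP_N} f\big(T^p x\big), \qquad N \geq 2.
\]
Almost everywhere convergence of these averages is due to Bourgain \cite{bou-p} for $f \in L^2$, and to Wierdl
\cite{wrl} for $f \in L^r$, $r > 1$; see also \cite{mtz}. It fails in $L^1$, as LaVictoire \cite{LaV} proved by
extending the method of Buczolich and Mauldin \cite{BM}. Between these results lies the theorem of Trojan \cite{tr},
which gives convergence in the Orlicz space $L(\log L)^2(\log \log L)$.

Our aim is a simple proof of Trojan's theorem. The argument turns out to cover a larger space. Let
\[
	\Phi(t) = t \log(e + t),
\]
and let $L \log L(X, \mu)$ consist of the measurable $f$ for which $\Phi(\abs{f})$ is integrable.
\begin{maintheorem}
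	\label{thm:A}
	If $f \in L \log L(X, \mu)$, and in particular if $f \in L(\log L)^2(\log \log L)(X, \mu)$, then the sequence
	$(\scrA_N f : N \geq 2)$ converges $\mu$-almost everywhere.
\end{maintheorem}
As in \cite{tr}, convergence on a dense class is taken from Bourgain's theorem, and what has to be proved is a
maximal inequality.
\begin{maintheorem}
	\label{thm:B}
	For all $f \in L \log L(X, \mu)$ and $\lambda > 0$,
	\[
		\mu\Big\{x \in X : \sup_{N \geq 2} \abs{\scrA_N f(x)} > \lambda \Big\}
		\leq C \int_X \Phi\big(\abs{f}/\lambda\big) {\: \rm d}\mu,
	\]
	where $C$ is an absolute constant.
\end{maintheorem}
Calder\'on's transference \cite{cald} reduces this to the shift on $\ZZ$, where the averages read
\[
	\calA_N f(x) = \frac{1}{\pi(N)} \sum_{p \in \PP_N} f(x+p).
\]
\begin{maintheorem}
	\label{thm:C}
	For all finitely supported $f: \ZZ \rightarrow \CC$ and $\lambda > 0$,
	\[
		\Big|\Big\{x \in \ZZ : \sup_{N \geq 2} \abs{\calA_N f(x)} > \lambda \Big\}\Big|
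		\leq C \sum_{x \in \ZZ} \Phi\big(\abs{f(x)}/\lambda\big),
	\]
	where $C$ is an absolute constant. In particular, for finite $F \subset \ZZ$ and $0 < \lambda < 1$,
	\begin{equation}
		\label{eq:1}
		\Big|\Big\{x \in \ZZ : \sup_{N \geq 2} \calA_N(\ind{F})(x) > \lambda \Big\}\Big|
		\leq 2 C \lambda^{-1} \log(e/\lambda) \abs{F}.
	\end{equation}
\end{maintheorem}
The main estimates of \cite{tr} are \eqref{eq:1} and its ergodic counterpart, with $\log^2(e/\lambda)$ in place of
$\log(e/\lambda)$. Lacey, Mousavi and Rahimi \cite{lmr} found a second proof, through sparse bounds, and obtained
\eqref{eq:1} itself under the Generalized Riemann Hypothesis. To our knowledge, the $L \log L$ inequality and the
unconditional form of \eqref{eq:1} are new.

Both earlier proofs approximate the Fourier multiplier of the prime averages by the circle method. They need
Vinogradov's estimate, Page's theorem, Gauss sums of exceptional characters, the sparsity of exceptional moduli, and
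a multi-frequency maximal inequality. The zero-free half-plane recently announced in \cite{qrh} would dispose of the
exceptional characters, at the price of a much deeper input. None of these results is used in our proof of
Theorems \ref{thm:B} and \ref{thm:C}.

Here is the idea. Since $\calA_N$ is a positive operator, its kernel need not be approximated; it is enough to
majorize it. Given $z \geq 2$, we take the Selberg sieve weight that sifts \emph{only by primes larger than $z$}.
Ignoring the smaller primes costs a factor $\log z$. In return, the weight is a constant plus a finite combination
of Ramanujan sums $c_q$, all with $q > z$. The constant gives an ordinary average. By the Cauchy--Schwarz inequality,
the other terms are bounded by a square function $\calS_z$ that does not depend on $N$. In this way we get
\[
	\sup_{N \geq 2} \abs{\calA_N f} \lesssim (\log z) \big(\calH f + \calS_z f\big),
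	\qquad
	\|\calS_z f\|_{\ell^2} \lesssim z^{-1/4} \|f\|_{\ell^2},
\]
where $\calH$ is a Hardy--Littlewood maximal function. There are no minor arcs and no error terms. The choice
$z = (e/\lambda)^4$ already gives \eqref{eq:1}, and letting $z$ depend on the size of $f$ gives all of
Theorem \ref{thm:C}.

The ingredients have the following origins. Selberg's weights, expanded in Ramanujan sums, form the enveloping sieve
of Ramar\'e and Ruzsa \cite{rr}; see also Green and Tao \cite{gt}. The version that leaves the small primes unsifted
is due to Ramar\'e \cite{ram}, who combined it with a band-limited cutoff to prove large sieve and restriction
inequalities for the primes. Proposition \ref{prop:1} follows from his work, and we give a full proof of it.
Maximal estimates for a single denominator go back to Wierdl \cite{wrl}, and identity \eqref{eq:8} is an elementary
case of the sampling argument of Magyar, Stein and Wainger \cite{msw}. Summing such estimates by orthogonality and
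the Cauchy--Schwarz inequality appears in Hong and Wang \cite[Section 3]{hw}. Balancing an $\ell^1$ bound against
an $\ell^2$ bound is the method of Fefferman \cite{feff}, Bourgain \cite{bou3} and Ionescu \cite{I}, which is also
used in \cite{tr, lmr}. What we add is the observation that Ramar\'e's weight yields the pointwise bound of
Proposition \ref{prop:2}. Its main term is linear in $f$ and depends on $z$ only through a scalar factor. Thanks to
this we do not need the log-convexity of $L^{1, \infty}$, which is the source of the factor $\log \log L$ in
\cite{tr}.

The sieve weight is built in Section \ref{sec:2} and turned into the pointwise bound in Section \ref{sec:3}.
Section \ref{sec:4} treats the square function, and Section \ref{sec:5} completes the proof of Theorem \ref{thm:C}.
Section \ref{sec:6} contains the $\ell^r$ bounds and the deduction of Theorems \ref{thm:B} and \ref{thm:A}.

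\subsection*{Notation}
Both $A \lesssim B$ and $B \gtrsim A$ mean that $A \leq CB$ with an absolute constant $C$. The letter $p$ always
denotes a prime. For a positive integer $q$, we let $A_q = \{1 \leq a \leq q : \gcd(a, q) = 1\}$ and
$\varphi(q) = \# A_q$, and $\omega(q)$ is the number of distinct prime factors of $q$. The distance on
$\TT = \RR/\ZZ$ is written $\dist$, and $\hat{f}(\xi) = \sum_{n \in \ZZ} f(n) e^{-2\pi i \xi n}$.

\section{Ramanujan sums}
\label{sec:2}
About the distribution of primes we need only the estimates of Chebyshev and Mertens \cite[Section 2.2]{mv},
\begin{equation}
	\label{eq:2}
	\pi(N) \gtrsim \frac{N}{\log N},
	\qquad
	\prod_{p \leq z} \Big(1 - \frac{1}{p}\Big)^{-1} \lesssim \log z,
	\qquad N, z \geq 2.
\end{equation}
The Ramanujan sum
\[
	c_q(n) = \sum_{a \in A_q} e^{2\pi i a n/q}
\]
is a real and even function of $n \in \ZZ$. By the Chinese remainder theorem it is multiplicative in $q$. Moreover,
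$c_p(n) = p-1$ if $p \mid n$, and $c_p(n) = -1$ otherwise. For square-free $q$ we put
\[
	u_q = \frac{(-1)^{\omega(q)}}{\varphi(q)} c_q = \prod_{p \mid q} u_p.
\]
Thus $u_q(n) = 1/\varphi(q)$ whenever $\gcd(n, q) = 1$. Since $u_p$ takes only the values $-1$ and $1/(p-1)$,
\begin{equation}
	\label{eq:3}
	u_p^2 = \frac{1}{p-1} + \frac{2-p}{p-1} u_p.
\end{equation}

\begin{proposition}[{cf. \cite[Sections 2 and 4]{ram}}]
	\label{prop:1}
	For all $z \geq 2$ and $R > 1$ there are real numbers $w_q$ such that the function
	\[
		\nu = 1 + \sum_{z < q \leq R^2} w_q c_q
	\]
	is non-negative on $\ZZ$, and
	\begin{equation}
		\label{eq:4}
		\nu(p) \gtrsim \frac{\log R}{\log z} \quad \text{for all primes } p > R,
		\qquad\qquad
		\sum_{z < q \leq R^2} q^{1/2} w_q^2 \lesssim 1.
	\end{equation}
\end{proposition}
\begin{proof}
	Let $\calD$ be the set of square-free integers in $[1, R]$ having no prime factor $p \leq z$. Note that
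	$1 \in \calD$. Define
	\[
		G = \sum_{d \in \calD} \frac{1}{\varphi(d)},
		\qquad
		\nu = \frac{1}{G} \Big(\sum_{d \in \calD} u_d \Big)^2.
	\]
	Then $\nu \geq 0$, and $\nu(p) = G$ for $p > R$. For square-free $d$ we have
	$1/\varphi(d) = \prod_{p \mid d} (p^{-1} + p^{-2} + \cdots)$. For each $n \leq R$, the product of the distinct
	prime factors of $n$ exceeding $z$ belongs to $\calD$. Therefore
	\[
		G \prod_{p \leq z} \Big(1 - \frac{1}{p}\Big)^{-1} \geq \sum_{n \leq R} \frac{1}{n} \geq \log R,
	\]
	and the first estimate in \eqref{eq:4} follows from \eqref{eq:2}.

	Now we expand the square. For $d, d' \in \calD$, write $d = ag$ and $d' = bg$ with $g = \gcd(d, d')$.
	By \eqref{eq:3},
	\[
		u_d u_{d'} = u_{ab} \prod_{p \mid g} u_p^2 = \sum_{km = g} \frac{\theta_k}{\varphi(m)} u_{abk},
		\qquad\text{where}\quad
		\theta_k = \prod_{p \mid k} \frac{2-p}{p-1} \in [-1, 1].
	\]
	Hence
	\[
		\nu = \frac{1}{G} \sum_{a, b, k, m} \frac{\theta_k}{\varphi(m)} u_{abk},
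	\]
	where the sum runs over pairwise coprime $a, b, k, m$ with $akm, bkm \in \calD$. We group the terms according
	to $q = abk$. This number is square-free, is at most $R^2$, and has no prime factor $p \leq z$, so either $q = 1$
	or $q > z$. The terms with $q = 1$ add up to $G^{-1} \sum_{m \in \calD} 1/\varphi(m) = 1$. Any other $q$ has
	$3^{\omega(q)}$ factorizations $q = abk$, and for each of them $m$ runs over a subset of $\calD$. So the
	coefficient of $u_q$ is at most $3^{\omega(q)}$ in absolute value. Thus $\nu$ has the required form, with $w_q$
	supported on square-free $q$ and $\abs{w_q} \leq 3^{\omega(q)}/\varphi(q)$. Finally,
	\[
		\sum_{q} q^{1/2} w_q^2 \leq \prod_p \bigg(1 + \frac{9 p^{1/2}}{(p-1)^2}\bigg) < \infty. \qedhere
	\]
\end{proof}

\section{Majorizing kernels}
\label{sec:3}
As a cutoff we use the Fej\'er kernel. For real $L \geq 1$ and $n \in \ZZ$, let
\[
	\psi_L(n) = \frac{1}{L} \psi\Big(\frac{n}{L}\Big),
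	\qquad\text{where}\quad
	\psi(t) = \bigg(\frac{\sin(\pi t/4)}{\pi t/4}\bigg)^2.
\]
The function $\psi$ is even and non-negative, and $\psi \geq \frac{1}{2}$ on $[-1, 1]$. Its Fourier transform on
$\RR$ is $4 \max\{0, 1 - 4\abs{\xi}\}$, so by the Poisson summation formula
\begin{equation}
	\label{eq:5}
	\widehat{\psi_L}(\xi) = 0 \qquad\text{if}\quad \dist(\xi, 0) \geq \frac{1}{4L}.
\end{equation}
Since $\psi(t) \lesssim (1+t^2)^{-1}$, the maximal function
\[
	\calH f = \sup_{L \geq 1} \psi_L * \abs{f}
\]
is bounded by a constant multiple of the Hardy--Littlewood maximal function on $\ZZ$. Hence
\begin{equation}
	\label{eq:6}
	\big|\{\calH f > \lambda\}\big| \lesssim \lambda^{-1} \|f\|_{\ell^1},
	\qquad
	\|\calH f\|_{\ell^2} \lesssim \|f\|_{\ell^2}.
\end{equation}
For $z \geq 2$ we introduce the square function
\[
	\calS_z f(x) = \Big(\sum_{q > z} q^{-1/2} \sup_{N \geq q^2} \big|(c_q \psi_N) * f(x)\big|^2 \Big)^{1/2}.
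\]

\begin{proposition}
	\label{prop:2}
	For all $N, z \geq 2$ and all finitely supported $f: \ZZ \rightarrow [0, \infty)$,
	\[
		\calA_N f \lesssim (\log z) \Big( \big(\psi_{N^{1/4}} + \psi_N\big) * f + \calS_z f \Big).
	\]
\end{proposition}
\begin{proof}
	Take $\nu$ from Proposition \ref{prop:1} with $R = N^{1/4}$. Treating the primes $p \leq R$ and $R < p \leq N$
	separately, and using $\psi, \nu \geq 0$ at all other integers, we obtain
	\[
		\ind{\PP_N} \lesssim R \psi_R + \frac{\log z}{\log N} N \nu \psi_N.
	\]
	By \eqref{eq:2}, $\pi(N) \gtrsim N/\log N \gtrsim R$. The kernels on the right are even, so
	\[
		\calA_N f
		\lesssim \psi_R * f + (\log z) \Big(\psi_N * f + \sum_{z < q \leq \sqrt{N}} w_q \, (c_q \psi_N) * f \Big).
	\]
	By the Cauchy--Schwarz inequality and \eqref{eq:4}, the absolute value of the last sum is at most
	\[
		\Big(\sum_{z < q \leq \sqrt{N}} q^{1/2} w_q^2\Big)^{1/2} \calS_z f \lesssim \calS_z f. \qedhere
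	\]
\end{proof}

\section{\texorpdfstring{$\ell^2$}{l2} theory}
\label{sec:4}
\begin{proposition}
	\label{prop:3}
	For all $z \geq 2$ and $f \in \ell^2(\ZZ)$,
	\[
		\|\calS_z f\|_{\ell^2} \lesssim z^{-1/4} \|f\|_{\ell^2}.
	\]
\end{proposition}
\begin{proof}
	For a fixed $q$, the arcs
	\[
		I_{a, q} = \Big\{\xi \in \TT : \dist(\xi, a/q) < \frac{1}{4q^2}\Big\}, \qquad 1 \leq a \leq q,
	\]
	are disjoint. Let $\frakM_q$ be the union of those with $a \in A_q$, and define $g_q \in \ell^2(\ZZ)$ by
	$\widehat{g_q} = \ind{\frakM_q} \hat{f}$. If $N \geq q^2$, then by \eqref{eq:5} the function
	$\widehat{\psi_N}(\cdot - a/q)$ vanishes outside $I_{a, q}$. Therefore
	\begin{equation}
		\label{eq:7}
		\sum_{a \in A_q} \widehat{\psi_N}(\xi - a/q) \hat{f}(\xi)
		=
		\sum_{a = 1}^q \widehat{\psi_N}(\xi - a/q) \widehat{g_q}(\xi).
	\end{equation}
	The multiplier on the left has the kernel $c_q \psi_N$, and the one on the right has the kernel
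	$q \ind{q\ZZ} \psi_N$. Since $q \psi_N(qm) = \psi_{N/q}(m)$, formula \eqref{eq:7} says that
	\begin{equation}
		\label{eq:8}
		(c_q \psi_N) * f(x) = \sum_{m \in \ZZ} \psi_{N/q}(m) g_q(x - qm).
	\end{equation}
	For $x = qy + b$, the right-hand side is bounded in absolute value by $\calH\big(g_q(q \,\cdot\, + b)\big)(y)$.
	We apply \eqref{eq:6} for each $b \in \{1, \ldots, q\}$, sum over $b$, and use Plancherel's theorem to get
	\begin{equation}
		\label{eq:9}
		\Big\| \sup_{N \geq q^2} \big|(c_q \psi_N) * f\big| \Big\|_{\ell^2}^2
		\lesssim \|g_q\|_{\ell^2}^2
		= \int_{\frakM_q} \abs{\hat{f}(\xi)}^2 {\: \rm d}\xi.
	\end{equation}

	Next, suppose that $\frakM_q$ meets $\frakM_{q'}$, where $q < q'$. Reduced fractions with different denominators
	are distinct modulo $1$, so for some $a \in A_q$ and $a' \in A_{q'}$,
	\[
		\frac{1}{q q'} \leq \dist(a/q, a'/q') < \frac{1}{2q^2}.
	\]
	Hence $q' > 2q$. In other words, the denominators $q$ for which $\frakM_q$ contains a given $\xi$ grow at least
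	geometrically, and so
	\[
		\sum_{q > z} q^{-1/2} \ind{\frakM_q}(\xi) \leq z^{-1/2} \sum_{j \geq 0} 2^{-j/2} \leq 4 z^{-1/2}.
	\]
	It remains to multiply \eqref{eq:9} by $q^{-1/2}$ and sum over $q > z$.
\end{proof}

\section{Weak type estimates}
\label{sec:5}
\begin{proof}[Proof of Theorem \ref{thm:C}]
	Replacing $f$ by $\abs{f}/\lambda$, we may assume that $f \geq 0$ and $\lambda = 1$. Write $f$ as the finite sum
	$\sum_{k \geq 1} f_k$, where
	\[
		f_1 = f \ind{\{f \leq 2\}},
		\qquad
		f_k = f \ind{\{2^{k-1} < f \leq 2^k\}} \quad\text{for } k \geq 2.
	\]
	Apply Proposition \ref{prop:2} to $f_k$ with $z = 16^k$. Summing over $k$ for a fixed $N$, and only then taking
	the supremum, we obtain
	\[
		\sup_{N \geq 2} \calA_N f \lesssim \calH g + h,
		\qquad\text{where}\quad
		g = \sum_{k \geq 1} k f_k,
		\quad
		h = \sum_{k \geq 1} k \, \calS_{16^k} f_k.
	\]
	On the support of $f_k$ we have $k \lesssim \log(e + f)$, thus $g \lesssim \Phi(f)$. Since $f_k^2 \leq 2^k f$,
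	Proposition \ref{prop:3} gives
	\[
		\|h\|_{\ell^2}
		\lesssim \sum_{k \geq 1} k 2^{-k} \|f_k\|_{\ell^2}
		\leq \sum_{k \geq 1} k 2^{-k/2} \|f\|_{\ell^1}^{1/2}
		\lesssim \|f\|_{\ell^1}^{1/2}.
	\]
	Consequently, by \eqref{eq:6} and Chebyshev's inequality,
	\[
		\Big|\Big\{\sup_{N \geq 2} \calA_N f > 1\Big\}\Big|
		\lesssim \|g\|_{\ell^1} + \|h\|_{\ell^2}^2
		\lesssim \sum_{x \in \ZZ} \Phi\big(f(x)\big).
	\]
	Estimate \eqref{eq:1} is the case $f = \ind{F}$, because $\log(e + 1/\lambda) \leq 2 \log(e/\lambda)$ for
	$0 < \lambda < 1$.
\end{proof}

\section{Applications}
\label{sec:6}
\subsection{\texorpdfstring{$\ell^r$}{lr} theory}
Wierdl's maximal inequality follows by integrating Theorem \ref{thm:C}. The constant obtained in \cite{tr} is of
order $(r-1)^{-4}$.
\begin{corollary}
	For all $r \in (1, 2]$ and $f \in \ell^r(\ZZ)$,
	\[
		\Big\| \sup_{N \geq 2} \abs{\calA_N f} \Big\|_{\ell^r} \lesssim (r-1)^{-2} \|f\|_{\ell^r}.
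	\]
\end{corollary}
\begin{proof}
	The function $f \ind{\{\abs{f} > \lambda\}}$ has finite support and differs from $f$ by at most $\lambda$.
	Hence, by Theorem \ref{thm:C},
	\[
		\Big|\Big\{\sup_{N \geq 2} \abs{\calA_N f} > 2\lambda\Big\}\Big|
		\lesssim \sum_{x : \abs{f(x)} > \lambda} \Phi\big(\abs{f(x)}/\lambda\big).
	\]
	We integrate against $\lambda^{r-1} {\rm d}\lambda$ and substitute $\lambda = s \abs{f(x)}$ to get
	\[
		\Big\| \sup_{N \geq 2} \abs{\calA_N f} \Big\|_{\ell^r}^r
		\lesssim \|f\|_{\ell^r}^r \int_0^1 s^{r-2} \log(e/s) {\: \rm d}s
		= \frac{r}{(r-1)^2} \|f\|_{\ell^r}^r. \qedhere
	\]
\end{proof}

\subsection{Pointwise convergence}
The two remaining steps are standard.
\begin{proof}[Proof of Theorem \ref{thm:B}]
	Fix integers $J, L \geq 2$, and let
	\[
		E = \Big\{x \in X : \max_{2 \leq N \leq L} \abs{\scrA_N f(x)} > \lambda\Big\}.
	\]
	For $x \in X$, put $F_x(n) = f(T^n x)$ if $0 \leq n < J + L$, and $F_x(n) = 0$ otherwise. Then
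	$\scrA_N f(T^n x) = \calA_N F_x(n)$ for $0 \leq n < J$ and $2 \leq N \leq L$. By Theorem \ref{thm:C},
	\[
		\sum_{0 \leq n < J} \ind{E}(T^n x) \leq C \sum_{0 \leq n < J+L} \Phi\big(\abs{f(T^n x)}/\lambda\big).
	\]
	Integration over $X$ yields $J \mu(E) \leq C (J + L) \int_X \Phi(\abs{f}/\lambda) {\: \rm d}\mu$. Divide by $J$,
	let $J \to \infty$, and then let $L \to \infty$.
\end{proof}

We have $\lambda \Phi(t/\lambda) \leq \Phi(t)$ for $\lambda \geq 1$, and $\lambda \mu(X) \leq 1$ for
$\lambda \leq 1$. So, by homogeneity, Theorem \ref{thm:B} also gives
\[
	\sup_{\lambda > 0} \lambda \cdot \mu\Big\{\sup_{N \geq 2} \abs{\scrA_N f} > \lambda\Big\}
	\lesssim \|f\|_{L \log L} := \inf\Big\{t > 0 : \int_X \Phi(\abs{f}/t) {\: \rm d}\mu \leq 1\Big\}.
\]
This contains the bound from $L(\log L)^2(\log \log L)$ to $L^{1, \infty}$ proved in \cite{tr}.

For the dense class we quote the result that serves the same purpose in \cite{tr}. It has not been used so far, and
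we need it only for bounded functions.
\begin{theorem}[Bourgain \cite{bou-p}; see also \cite{wrl, mtz}]
	\label{thm:bou}
	If $f \in L^\infty(X, \mu)$, then $(\scrA_N f : N \geq 2)$ converges $\mu$-almost everywhere.
\end{theorem}
It does not matter here whether $T$ is invertible. The conclusion depends only on the law of the stationary sequence
$(f \circ T^n : n \geq 0)$, and that law extends to a two-sided stationary sequence.

\begin{proof}[Proof of Theorem \ref{thm:A}]
	Let $f \in L \log L(X, \mu)$, and set
	\[
		\Omega = \limsup_{N, N' \to \infty} \big|\scrA_N f - \scrA_{N'} f\big|,
		\qquad
		h_m = f \ind{\{\abs{f} > m\}}.
	\]
	The function $f - h_m$ is bounded, so by Theorem \ref{thm:bou} we have
	$\Omega \leq 2 \sup_{N} \abs{\scrA_N h_m}$ almost everywhere. For each $\lambda > 0$, Theorem \ref{thm:B} now
	gives
	\[
		\mu\{\Omega > 2\lambda\} \leq C \int_{\{\abs{f} > m\}} \Phi\big(\abs{f}/\lambda\big) {\: \rm d}\mu.
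	\]
	Since $\Phi(\abs{f}/\lambda)$ is integrable, the right-hand side tends to zero as $m \to \infty$. Hence
	$\Omega = 0$ almost everywhere.
\end{proof}

\end{document}
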